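# Dual Averaging for Hölder Extension: Sharp Rates and the Limits of Markov Type

Claude

*Autonomous unpublished manuscript*

**Abstract.** An $\alpha$-Hölder map from a subset of a metric space into Euclidean space extends to the whole space, but for $\alpha>1/2$ its Hölder constant may have to grow. We determine the order of this growth for every fixed $\alpha\in(1/2,1)$. It is $n^{\alpha-1/2}/\log n$ when the target has dimension $n$, and $(\log N)^{\alpha-1/2}/(\log\log N)^{\alpha+1/2}$ when the subset has $N$ points. This improves the known lower bounds polynomially in $n$ and $\log N$, and answers two questions of Naor and Rabani in the negative. The extension is built from a regularized projection of the kind used in dual averaging. We also disprove the finite-dimensional strengthening of Ball's extension theorem conjectured by Naor and Rabani: for every $\varepsilon>0$, there is a metric space with Markov type $p$ for all $p<2$ on which extending Lipschitz maps into $\ell_2^n$ costs a factor of order at least $n^{1/2-\varepsilon}$.

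## 1 Introduction

This paper studies how much regularity is lost when a map is extended from a subset of a metric space to the whole space. For $0<\alpha\le1$, write $\|f\|_{\mathrm{Lip}(\alpha)}$ for the $\alpha$-Hölder constant of $f$. Let $e^\alpha(X,Z)$ be the infimum of those $K$ for which every map $f$ from a subset $S\subseteq X$ into $Z$ has an extension $F:X\to Z$ with $\|F\|_{\mathrm{Lip}(\alpha)}\le K\|f\|_{\mathrm{Lip}(\alpha)}$. Define $e^\alpha_N(X,Z)$ in the same way with $|S|\le N$, and put $e=e^1$.

Two cases are classical. Minty [Min70] showed that Hilbert-valued maps extend without loss when $\alpha\le1/2$. When $\alpha=1$, extending each coordinate separately gives $e(X,\ell_2^n)\le\sqrt n$. Between these cases, Kalton [Kal04, Problem 11.3] conjectured the upper bound $e^\alpha(\ell_\infty,\ell_2^n)\lesssim n^{\alpha-1/2}$. Naor and Rabani [NR17, Questions 2 and 3] asked whether

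$$e^\alpha(\ell_\infty,\ell_2^n)\gtrsim n^{\alpha-1/2}\qquad\text{and}\qquad e_N^\alpha(\ell_\infty,\ell_2)\gtrsim(\log N)^{\alpha-1/2}.\tag{1}$$

They expected positive answers, and proved lower bounds with strictly smaller exponents. They also conjectured a general principle [NR17, Question 6], which for Euclidean targets says that

$$e(X,\ell_2^n)=O(n^{1/p-1/2})\quad\text{whenever $X$ has Markov type $p\in[1,2]$.}\tag{2}$$

The case $p=2$ is Ball's extension theorem [Bal92].

We answer all three questions. Our first contribution is the exact order of both quantities in (1). The exponent $\alpha-1/2$ is correct, but both inequalities fail, by logarithmic factors that we identify. Our second contribution is a counterexample to (2) for every $1<p<2$. It shows that Markov type below two does not guarantee any power saving over the trivial bound $\sqrt n$.

The upper bounds use a stable regularized projection, as does the analysis of distributed dual averaging by Duchi, Agarwal and Wainwright [DAW12]. In their method, each node of a network holds a dual vector, and all nodes apply the same regularized projection. Disagreement between outputs is then controlled in the dual space, and the error splits into an optimization term and a deviation term. We treat each point of $X$ as a node whose dual vector records its distances to the data. A similar splitting results, and averaging over stepsizes reduces the deviation term by a logarithmic factor.

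Section 2 describes the construction, Section 3 states the results, and Section 4 compares them with earlier work. Section 5 proves the basic bound. Section 6 derives the rates and the matching lower bound, and Section 7 gives the counterexample to (2).

**Notation:** The Euclidean norm is $\|\cdot\|$, and the Hilbert–Schmidt norm is $\|\cdot\|_{\rm HS}$. The symbols $\lesssim,\gtrsim,\asymp$ hide universal constants, unless a subscript lists parameters on which they depend. We write $\operatorname{avg}$ for a normalized integral.

## 2 Problem set-up and algorithm

### 2.1 Extension from a finite set

In this section, $1/2<\alpha<1$, the set $S$ is a finite nonempty subset of a metric space $(X,d)$, and $f$ maps $S$ into a Hilbert space $H$ with $\|f\|_{\mathrm{Lip}(\alpha)}\le1$. Put $r(x)=d(x,S)$.

A *dictionary* is a finite family of vectors $y_i\in H$ and 1-Lipschitz functions $d_i:X\to[0,\infty)$ such that, for all indices $i,k$ and all $x\in X$, $s\in S$,

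$$\|y_i-y_k\|\le2d_i(x)^\alpha+2d_k(x)^\alpha,\qquad \|y_i-f(s)\|\le2d_i(x)^\alpha+d(x,s)^\alpha.\tag{3}$$

We use two examples.

- The *point dictionary* enumerates $S=\{s_i\}$ and sets $y_i=f(s_i)$ and $d_i(x)=d(x,s_i)$.
- The *net dictionary at scale $\rho$* takes a maximal $\rho^\alpha$-separated subset $\{y_i\}$ of $f(S)$. It sets $S_i=\{s\in S:\|f(s)-y_i\|\le\rho^\alpha\}$ and $d_i(x)=\rho+d(x,S_i)$. The sets $S_i$ cover $S$.

In both cases (3) follows from the triangle inequality and the subadditivity of $t^\alpha$. For the net dictionary, pass through the point of $S_i$ nearest to $x$.

### 2.2 The dual averaging projection

Dual averaging [Nes09] turns a dual vector $z$ into a primal point by minimizing $\langle z,\cdot\rangle$ plus a proximal function. Our primal set is the probability simplex $\Delta$ on the indices of a dictionary. For $\mu\in\Delta$, define the mean $y(\mu)=\sum_i\mu_iy_i$ and the variance

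$$V(\mu)=\sum_i\mu_i\|y_i\|^2-\|y(\mu)\|^2=\frac12\sum_{i,k}\mu_i\mu_k\|y_i-y_k\|^2.$$

The function $V$ is concave on $\Delta$. For an inverse stepsize $\tau>0$, the projection

$$\Pi(z,\tau)=\operatorname*{argmin}_{\mu\in\Delta}\Big\{\langle z,\mu\rangle-V(\mu)+\tau\sum_i\mu_i\log\mu_i\Big\}\tag{4}$$

is therefore unique. The entropy term forces all its coordinates to be positive.

### 2.3 Extension by dual averaging

The construction has two parameters, a number $\lambda>0$ and an integer $J\ge1$. For each scale $j\in\mathbb Z$, choose a dictionary and put $\tau_j=2^{2\alpha j}/\lambda$. With that dictionary, each point $x$ computes

$$g(x)=\big(d_i(x)^{2\alpha}\big)_i,\qquad \mu(x)=\Pi(9g(x),\tau_j),\qquad G_j(x)=y(\mu(x)).\tag{5}$$

Call $x$ *good at scale $j$* if

$$\langle g(x),\mu(x)\rangle\le10^4\cdot2^{2\alpha j}.$$

For $x\notin S$, the window $\mathcal J(x)=\{j:2r(x)\le2^j<2^{J+1}r(x)\}$ contains exactly $J$ integers. A scale $j\in\mathcal J(x)$ is *admissible for $x$* if every point within distance $r(x)/2$ of $x$ is good at scale $j$. Define

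$$w_j(x)=\sup\big\{\big(r(u)/2-d(x,u)\big)_+:\ j\text{ is admissible for }u\big\},$$

with $\sup\emptyset=0$. The output equals $f$ on $S$, and elsewhere it is the local average

$$F(x)=\sum_jp_j(x)G_j(x),\qquad p_j(x)=\frac{w_j(x)}{\sum_lw_l(x)}.\tag{6}$$

## 3 Main results and consequences

### 3.1 Regularity of the extension

Our first result splits the Hölder constant of $F$ into two terms.

**Theorem 1 (Basic extension bound).** *Suppose that every $x\notin S$ has at least $J/2$ admissible scales. Then (6) is well defined, and*

$$\|F\|_{\mathrm{Lip}(\alpha)}\lesssim2^J+\lambda^{\alpha-1/2}\min\Big\{1,\frac1{(2\alpha-1)(1-\alpha)J}\Big\}.$$

The first term is the bias from regularizing at scales up to $2^J$ times the distance to $S$. The second measures disagreement between nearby points. Two points at distance $\delta$ can disagree substantially only at scales near $\lambda\delta$, and each scale has weight $O(1/J)$.

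### 3.2 Rates, dimension and cardinality

The two dictionaries give the following rates.

**Theorem 2 (Upper bounds).** *Let $X$ be any metric space and $1/2<\alpha<1$.*

*(a) For $n\ge2$,*
$$e^\alpha(X,\ell_2^n)\lesssim\frac{n^{\alpha-1/2}}{1+(1-\alpha)(2\alpha-1)^2\log n}.$$

*(b) For $N\ge16$,*
$$e_N^\alpha(X,\ell_2)\lesssim_\alpha\frac{(\log N)^{\alpha-1/2}}{(\log\log N)^{\alpha+1/2}}.$$

The next result, with $p=1$, shows that no other construction does better.

**Proposition 1 (Lower bound).** *Let $1/2<\alpha<1$, $1\le p\le2$ and $n\ge2$. There are finite sets $S\subseteq X\subseteq\ell_p^{2n}$ with $|S|\le(7n)^n$, and a map $f:S\to\ell_2^n$ with $\|f\|_{\mathrm{Lip}(\alpha)}\le1$, such that every extension $F:X\to\ell_2^n$ satisfies*

$$\|F\|_{\mathrm{Lip}(\alpha)}\gtrsim\frac{n^{\alpha/p-1/2}}{1+(1-\alpha)\log n}.$$

**Corollary 1.** *For $1/2<\alpha<1$, $n\ge2$ and $N\ge16$,*

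$$e^\alpha(\ell_\infty,\ell_2^n)\asymp_\alpha\frac{n^{\alpha-1/2}}{\log n},\qquad e_N^\alpha(\ell_\infty,\ell_2)\asymp_\alpha\frac{(\log N)^{\alpha-1/2}}{(\log\log N)^{\alpha+1/2}}.$$

*The same holds with $\ell_1$ in place of $\ell_\infty$.*

Thus both inequalities in (1) fail for every $\alpha\in(1/2,1)$. The true rate lies a logarithmic factor below Kalton's conjectured bound. For $\alpha\ge3/4$, Theorem 2(a) and Proposition 1 agree up to universal constants, so the logarithm appears once $1-\alpha$ exceeds order $1/\log n$.

### 3.3 Domains of Markov type below two

A metric space has *Markov type $p$* [Bal92] if there is a constant $C$ such that

$$\sum_{i,j}(A^t)_{ij}\,d(x_i,x_j)^p\le Ct\sum_{i,j}A_{ij}\,d(x_i,x_j)^p$$

for all finite symmetric stochastic matrices $A$, integers $t\ge1$ and points $x_i$.

Naor and Rabani [NR17, Question 6] conjectured that $e(X,Z)\le Kn^{1/p-1/q}$ for $1\le p\le q<\infty$ and every $n$-dimensional normed space $Z$. Here $K$ may depend on $p$, $q$, the Markov type $p$ constant of $X$ and the metric Markov cotype $q$ constant of $Z$. For $Z=\ell_2^n$ and $q=2$, the last constant is finite and independent of $n$. Their conjecture therefore contains (2).

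Every space $(X,d^\alpha)$ has Markov type $1/\alpha$, and Theorem 2 shows that (2) holds for such spaces. It fails in general.

**Theorem 3 (Markov type does not suffice).** *For every $\varepsilon\in(0,1/2)$ there is a metric space $(X,d)$ with the following properties.*

*(a) For every $p\in[1,2)$, the space $(X,d^{p/2})$ has a bi-Lipschitz embedding into Hilbert space. In particular, $X$ has Markov type $p$.*

*(b) For every $n\ge1$, we have $e(X,\ell_2^n)\gtrsim_\varepsilon n^{1/2-\varepsilon}$.*

Given $1<p<2$, any choice $\varepsilon<1-1/p$ contradicts (2).

## 4 Related work

To our knowledge, the best previous lower bounds are those of Naor and Rabani [NR17, Theorem 4]:

$$e^\alpha(\ell_\infty,\ell_2^n)\gtrsim n^{\frac{2\alpha-1}{4\alpha}}+n^{\alpha^2-\frac12},\qquad e_N^\alpha(\ell_\infty,\ell_2)\gtrsim(\log N)^{\frac{2\alpha-1}{4\alpha}}+\Big(\frac{\log N}{\log\log N}\Big)^{\alpha^2-\frac12}.$$

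At $\alpha=3/4$, for example, they give $n^{1/6}$, while the true order is $n^{1/4}/\log n$. Their general conjecture was modelled on a theorem of König, Retherford and Tomczak-Jaegermann [KRT80] for linear operators. Recent work settles Ball's extension problem for the targets $L_1$ and $\ell_1$ [Nao26, Ope26]. Those dimension-free results concern a different question and are not used here.

Several ingredients of our proofs come from earlier work.

- Lemma 1 is a version, for the projection (4), of the Lipschitz estimate in [DAW12, Appendix A.3]. The two-term bound in Theorem 1 resembles the error decomposition of that paper.
- Without its entropy term, (4) is the kind of variational problem used in classical proofs of the theorems of Kirszbraun [Kir34] and Minty [Min70].
- Averaging over a window of scales, and telescoping the growth of the data across it, are techniques of Fakcharoenphol, Harrelson, Rao and Talwar [FHRT03] and of Lee and Naor [LN05].
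- Extracting a linear map from an extension, with data on a net of a Euclidean subspace, is the lower-bound strategy of Johnson and Lindenstrauss [JL84]. Naor and Rabani adapted it to Hölder maps with a polynomial loss. We reduce the loss to a logarithm by using a grid with edges of many different lengths.
- Section 7 uses tensor powers of a Euclidean subspace of $\ell_1$, as in Indyk and Szarek [IS10]. It also uses recursive replacement in the spirit of Laakso [Laa02], and a sum of kernels over scales as in Assouad [Ass83].

## 5 Basic analysis of the extension

### 5.1 Setting up the analysis

We need two facts about the projection, whose proofs are in Appendix A. The first converts disagreement between dual vectors into disagreement between outputs.

**Lemma 1.** *Let $\mu=\Pi(z,\tau)$ and $\mu'=\Pi(z',\tau)$, and define $\sigma\ge0$ by $\sigma^2=\sum_i(\mu_i+\mu_i')(z_i-z_i')^2$. Then*
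$$\|y(\mu)-y(\mu')\|^2\le\min\{\sigma,\ \sigma^2/\tau\}.$$

The second identifies good points. Put $Z_x(t)=\log\sum_i\exp(-g_i(x)/t)$, which is nondecreasing in $t>0$.

**Lemma 2.** *If $\mu=\Pi(9g(x),\tau)$, then $\langle g(x),\mu\rangle\le2\tau\,[Z_x(2\tau)-Z_x(\tau/9)]$.*

We can now describe the map $G_j$ at a single scale.

**Lemma 3.** *Let $\rho=2^j$, and let $x$ be good at scale $j$. Then*
$$\|G_j(x)-f(s)\|\lesssim\rho^\alpha+d(x,s)^\alpha\qquad(s\in S).\tag{7}$$
*If $x'$ is also good at scale $j$ and $0<\delta=d(x,x')\le\rho$, then*
$$\|G_j(x)-G_j(x')\|\lesssim\lambda^{\alpha-1/2}\delta^\alpha\min\{u^{\alpha-1/2},u^{\alpha-1}\},\qquad u=\frac{\rho}{\lambda\delta}.\tag{8}$$

*Proof.* Average the second inequality in (3) over $\mu(x)$. Jensen's inequality gives
$$\|G_j(x)-f(s)\|\le2\langle g(x),\mu(x)\rangle^{1/2}+d(x,s)^\alpha,$$
which proves (7).

Since $d_i$ is 1-Lipschitz and $1<2\alpha<2$, the mean value theorem gives

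$$|g_i(x)-g_i(x')|^2\le4\delta^2(d_i(x)+\rho)^{4\alpha-2}\le8\delta^2\rho^{2\alpha-2}\big(g_i(x)+\rho^{2\alpha}\big).$$

The same bound holds with $x'$ on the right. Average the first bound over $\mu(x)$ and the second over $\mu(x')$. Both points are good, so the quantity in Lemma 1 satisfies $\sigma\lesssim\delta\rho^{2\alpha-1}$. Hence

$$\|G_j(x)-G_j(x')\|^2\lesssim\min\{\delta\rho^{2\alpha-1},\ \lambda\delta^2\rho^{2\alpha-2}\}.$$

Substituting $\rho=u\lambda\delta$ gives (8). ∎

### 5.2 Proof of Theorem 1

Each $w_j$ is 1-Lipschitz. Since $r(u)\le r(x)+d(x,u)$, we have $w_j(x)\le r(x)/2$, with equality when $j$ is admissible for $x$. For $x\notin S$, it follows that

$$\sum_jw_j(x)\ge Jr(x)/4\qquad\text{and}\qquad p_j(x)\le2/J.\tag{9}$$

Suppose $w_j(x)>0$. Then $j$ is admissible for some $u$ with $d(x,u)<r(u)/2$. Thus $x$ is good at scale $j$, and $\frac23r(x)<r(u)<2r(x)$. Consequently

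$$r(x)<2^j<2^{J+2}r(x).\tag{10}$$

At most $J+2\le3J$ weights are therefore nonzero at $x$, and (6) is well defined. By (7) and (10),

$$\|G_j(x)-f(s)\|\lesssim2^Jd(x,s)^\alpha\qquad\text{whenever }p_j(x)>0,\ s\in S.\tag{11}$$

The same bound holds for $\|F(x)-f(s)\|$ at every $x\in X$.

Now fix distinct $x,x'$. Put $\delta=d(x,x')$ and $r=r(x)$, and let $s\in S$ be nearest to $x$. If $\delta\ge r$, comparing both values with $f(s)$ gives $\|F(x)-F(x')\|\lesssim2^J\delta^\alpha$.

Suppose instead that $\delta<r$, so that neither point lies in $S$. Write $p_j=p_j(x)$, $p_j'=p_j(x')$ and $q_j=\min\{p_j,p_j'\}$. Then

$$\begin{aligned}F(x)-F(x')={}&\sum_jq_j\big(G_j(x)-G_j(x')\big)\\&+\sum_j(p_j-q_j)\big(G_j(x)-f(s)\big)-\sum_j(p_j'-q_j)\big(G_j(x')-f(s)\big).\end{aligned}\tag{12}$$

By (9),

$$\sum_j|p_j-p_j'|\le\frac{2\sum_j|w_j(x)-w_j(x')|}{\sum_jw_j(x)}\le\frac{48\delta}{r}.$$

Together with (11), this bounds the second line of (12) by a constant times $(\delta/r)2^Jr^\alpha\le2^J\delta^\alpha$.

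If $q_j>0$, both points are good at scale $j$ and $\delta<2^j$, so (8) applies. The minimum in (8) is at most $1$. Its sum over all $j\in\mathbb Z$ is at most

$$\frac1{1-2^{-(\alpha-1/2)}}+\frac1{1-2^{-(1-\alpha)}}\lesssim\frac1{(2\alpha-1)(1-\alpha)}.$$

Using either $\sum_jq_j\le1$ or $q_j\le2/J$ in the first line of (12) completes the proof. ∎

## 6 Extension rates, dimension, and cardinality

### 6.1 Proof of Theorem 2

Put $\beta=\alpha-1/2$.

**Finite dimension.** It suffices to treat finite $S$. Indeed, extensions from the finite subsets that contain a fixed $s_0\in S$ are pointwise bounded. By Tychonoff's theorem they have a pointwise cluster point, which extends $f$ with the same Hölder bound.

Take $\lambda=n$, and at scale $\rho=2^j$ use the net dictionary. We claim that every $x$ with $r(x)\le\rho$ is good.

Let $k$ minimize $d_k(x)$. Then $d_k(x)\le2\rho$, so $Z_x(\tau_j/9)\ge-36n$. By (3), $\|y_i-y_k\|^2\le16g_i(x)$ for every $i$. The vectors $(y_i-y_k)/\rho^\alpha$ are 1-separated in $\mathbb R^n$. Comparing volumes shows that at most $(2t+3)^n$ of them have norm in $[t,t+1)$. Hence

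$$Z_x(2\tau_j)\le\log\sum_{t=0}^\infty(2t+3)^ne^{-nt^2/32}\le n\log\sum_{t=0}^\infty(2t+3)e^{-t^2/32}\le4n.$$

Lemma 2 gives $\langle g(x),\mu(x)\rangle\le80\rho^{2\alpha}$, proving the claim.

If $j\in\mathcal J(x)$ and $d(x,x')\le r(x)/2$, then $r(x')\le2^j$. So every scale in $\mathcal J(x)$ is admissible.

Apply Theorem 1 with $J=\lceil\frac\beta2\log_2n\rceil$. Its second term has the required size, because $J\gtrsim(2\alpha-1)\log n$. Its first term satisfies

$$2^J\le2n^{\beta/2}\le\frac{2n^\beta}{1+\frac\beta2\log n},$$

and $\beta/2\ge(1-\alpha)(2\alpha-1)^2$. This proves (a).

**Finite cardinality.** Use the point dictionary at every scale, with

$$J=\Big\lceil\frac\beta2\log_2\log N\Big\rceil,\qquad\lambda=\frac{\log N}{J}.$$

Fix $x\notin S$. If $d(x,x')\le r(x)/2$, then $g_i(x)/4\le g_i(x')\le3g_i(x)$ for every $i$. Since $\tau_{j+1}\ge2\tau_j$, Lemma 2 gives, at scale $j$,

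$$\langle g(x'),\mu(x')\rangle\le2\tau_j\big[Z_x(8\tau_j)-Z_x(\tau_j/27)\big]\le2\tau_ja_j,$$

where $a_j=Z_x(\tau_{j+3})-Z_x(\tau_{j-5})\ge0$.

Let $j_0=\min\mathcal J(x)$. We have $Z_x\le\log N$ everywhere, and

$$Z_x(\tau_{j_0-5})\ge-r(x)^{2\alpha}/\tau_{j_0-5}\ge-256\lambda.$$

Each increment $Z_x(\tau_{l+1})-Z_x(\tau_l)$ occurs in at most eight of the $a_j$. Therefore

$$\sum_{j\in\mathcal J(x)}a_j\le8(\log N+256\lambda)\le2056J\lambda.$$

At least $J/2$ of these scales have $a_j\le4112\lambda$, and all such scales are admissible. Theorem 1 now gives

$$\|F\|_{\mathrm{Lip}(\alpha)}\lesssim_\alpha(\log N)^{\beta/2}+\frac{(\log N)^\beta}{J^{1+\beta}},$$

which proves (b). ∎

### 6.2 Proof of Proposition 1

We use Kashin's theorem [Kas77]: there is a universal $c_0>0$ such that, for every $n$, some $n$-dimensional subspace $E\subset\mathbb R^{2n}$ satisfies $\|x\|_1\ge c_0\sqrt n\|x\|$ for all $x\in E$. This subspace is our copy of $\ell_2^n$. Set

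$$h=\lceil4\sqrt n/c_0\rceil,\qquad R=n(2h+1),\qquad b=\lceil e^{1/(1-\alpha)}\rceil,\qquad M=\lfloor\log_b(2R+1)\rfloor.$$

Then $b^{1-\alpha}<4$ and $M\lesssim(1-\alpha)\log n$.

**The metric.** Let $u\in\{0,\dots,b^M-1\}$ be a shift, to be chosen later. For $k\in\mathbb Z$, let $w(k)$ be the largest of $1,b,\dots,b^M$ that divides $k+u$. If $u$ is uniformly random, then for every fixed $k$,

$$\mathbb E\,w(k)\le\sum_{j=0}^Mb^jb^{-j}=M+1.\tag{13}$$

Choose $\varphi:\mathbb Z\to\mathbb R$ with $\varphi(k)-\varphi(k-1)=w(k)^{1/\alpha}$. Let $t\le2R+1$ be a positive integer, with $b^j\le t<b^{j+1}$. Among any $t$ consecutive integers, at least $t/(2b^j)$ have $w\ge b^j$. Thus

$$\big(\varphi(k+t)-\varphi(k)\big)^\alpha\ge\Big(\frac t{2b^j}\Big)^\alpha b^j\ge\frac{t}{2b^{1-\alpha}}\ge\frac t8.$$

Let $X=\{-R-1,\dots,R\}^{2n}$, with the metric

$$d(v,v')=\Big(\sum_i|\varphi(v_i)-\varphi(v_i')|^p\Big)^{1/p}.$$

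This space is isometric to a subset of $\ell_p^{2n}$. The preceding estimate and Hölder's inequality give

$$d(v,v')^\alpha\ge\tfrac18\|v-v'\|_{p/\alpha}\ge\tfrac1{16}n^{\alpha/p-1}\|v-v'\|_1.\tag{14}$$

**The data.** Let $\mathcal B$ be the ball of radius $R$ in $E$ centered at zero, and let $\Sigma$ be its boundary. Take a maximal $h$-separated set $\mathcal N\subset\Sigma$. It has at most $(1+2R/h)^n\le(7n)^n$ points.

Write $\lceil z\rceil$ for the coordinatewise ceiling. For distinct $z,z'\in\mathcal N$,

$$\big\|\lceil z\rceil-\lceil z'\rceil\big\|_1\ge c_0\sqrt n\|z-z'\|-2n\ge\tfrac12c_0\sqrt n\|z-z'\|.$$

Put $S=\{\lceil z\rceil:z\in\mathcal N\}$, and define $f(\lceil z\rceil)=az$, where $a=c_0n^{\alpha/p-1/2}/32$. By (14), $\|f\|_{\mathrm{Lip}(\alpha)}\le1$.

**The obstruction.** Let $F:X\to E$ extend $f$ with Hölder constant $K$. Along each grid edge,

$$\|F(v)-F(v-e_i)\|\le Kw(v_i).\tag{15}$$

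Interpolate $F$ multilinearly on each unit cube. This gives a Lipschitz map from $[-R-1,R]^{2n}$ into $E$, still denoted by $F$. On the cube $\{x:\lceil x\rceil=v\}$ it equals a polynomial $Q_v$, and $\|\partial_iQ_v\|\le Kw(v_i)$ there.

For almost every $x\in\mathcal B$, the function $\lceil\cdot\rceil$ is constant near $x$ within $E$. The derivative $DQ_v$ has range in $E$, so its trace on $E$ equals its trace on $\mathbb R^{2n}$. Therefore, almost everywhere on $\mathcal B$,

$$\operatorname{div}_EF(x)\le K\sum_iw(\lceil x_i\rceil).\tag{16}$$

For $x\in\Sigma$, choose $z\in\mathcal N$ with $\|x-z\|\le h$. The value $F(x)$ is a convex combination of values at the vertices of its cube. Join each such vertex to $\lceil z\rceil$, moving one coordinate at a time. By (15),

$$\|F(x)-ax\|\le ah+K\sum_i\sum_{|l|\le h}w(\lceil x_i\rceil+l).\tag{17}$$

The divergence theorem on $\mathcal B$ gives

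$$\operatorname*{avg}_{\mathcal B}\operatorname{div}_EF=\frac n{R^2}\operatorname*{avg}_\Sigma\langle F(x),x\rangle\ge na-\frac nR\operatorname*{avg}_\Sigma\|F(x)-ax\|.$$

Since $h/R\le1/2$, inequalities (16) and (17) imply $na/2\le K\,\Gamma(u)$, where

$$\Gamma(u)=\operatorname*{avg}_{\mathcal B}\sum_iw(\lceil x_i\rceil)+\frac nR\operatorname*{avg}_\Sigma\sum_i\sum_{|l|\le h}w(\lceil x_i\rceil+l).$$

The number $\Gamma(u)$ does not depend on $F$. By (13) and the choice of $R$, its mean over $u$ is at most $4n(M+1)$. Fix a shift with $\Gamma(u)\le4n(M+1)$. For this shift, every extension has $K\ge a/(8(M+1))$. ∎

### 6.3 Proof of Corollary 1

The upper bounds are Theorem 2. For the lower bounds, take $p=1$ in Proposition 1. The resulting finite space embeds isometrically in both $\ell_1$ and $\ell_\infty$, which gives the first estimate.

For the second, let $n$ be the largest integer with $(7n)^n\le N$. For large $N$ we have $n\asymp\log N/\log\log N$. An extension into $\ell_2$ can be projected orthogonally onto $\ell_2^n$, so Proposition 1 applies. Bounded values of $N$ are covered by $e_N^\alpha\ge1$. ∎

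## 7 Extension rates under Markov type

We prove Theorem 3 by repeating the derivative argument of Section 6.2 at widely separated scales. The obstructions to extension multiply from one scale to the next, while the separation keeps the Markov type constants bounded.

Fix an integer $m\ge\max\{4,3^{1/(2\varepsilon)}\}$, and put $B=2^m$ and $\kappa=\sqrt{B/3}>1$. For each $k\ge1$ we construct a finite space $X_k$, using the parameters

$$n=m^k,\qquad\Lambda=\kappa^k,\qquad\eta=\frac1{200B^2n\Lambda}.$$

### 7.1 A norm indexed by a tree

Index the coordinates of $\mathbb R^{B^k}$ by the leaves of a complete $B$-ary tree of height $k$. A *block of height $h$* is the set of leaves below a vertex of height $h$, with leaves at height zero. Write $v_I$ for the restriction of $v$ to a block $I$, extended by zero. Define

$$\|x\|_\star=\max\big\{\langle u,x\rangle:\ \|u_I\|\le\kappa^{\operatorname{height}(I)}\text{ for every block }I\big\}.$$

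This is a norm, and setting coordinates to zero does not increase it. Moreover,

$$\|x\|_\star\le\kappa^h\|x\|\quad\text{if $x$ is supported in a block of height $h$.}\tag{18}$$

Label the children of each vertex by the sign vectors $\zeta\in\{-1,1\}^m$. Let $E_0=\mathbb R$, and define recursively

$$E_h=\Big\{\Big(\sum_{l=1}^m\zeta_lv_l\Big)_{\zeta}:\ v_1,\dots,v_m\in E_{h-1}\Big\}\subset\mathbb R^{B^h}.$$

Then $\dim E_h=m^h$. For a block $I$ of height $h$, let $E_I$ be the copy of $E_h$ supported on $I$. If $h\ge1$, let $W_I$ be the orthogonal sum of the spaces $E_{I'}$ over the $B$ children $I'$ of $I$. Note that $E_I\subseteq W_I$.

**Lemma 4.** *Let $I$ have height $h$. Then $\|v\|_\star\ge\kappa^h\|v\|/3$ for $v\in E_I$. If $h\ge1$, then $\|v\|_\star\ge\kappa^h\|v\|/(3B)$ for $v\in W_I$.*

*Proof.* Expanding the fourth power gives $\mathbb E_\zeta\|\sum_l\zeta_lv_l\|^4\le3(\sum_l\|v_l\|^2)^2$. For $v\in E_I$ and $h\ge1$, this says that

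$$\sum_{I'\text{ child of }I}\|v_{I'}\|^4\le\kappa^{-2}\|v\|^4.\tag{19}$$

Let $v\in E_I$ be a unit vector. Pick a leaf $i$ with probability $v_i^2$, and let $I=I_0\supset I_1\supset\dots\supset I_h=\{i\}$ be the blocks leading to it. Since $v_{I_t}\in E_{I_t}$, inequality (19) shows that $Y_t=\kappa^{2t}\|v_{I_t}\|^2$ is a nonnegative supermartingale with $Y_0=1$. By the maximal inequality, the set $A$ of leaves with $\max_tY_t\le2$ has probability at least $1/2$.

Let $u$ equal $\kappa^hv/\sqrt2$ on $A$ and zero elsewhere. A block $I'\subseteq I$ of height $h-t$ that meets $A$ has $\|v_{I'}\|^2\le2\kappa^{-2t}$, so $\|u_{I'}\|\le\kappa^{h-t}$. The constraints for blocks containing $I$ hold because $\|u\|\le\kappa^h$. Hence

$$\|v\|_\star\ge\langle u,v\rangle\ge\frac{\kappa^h}{2\sqrt2}\ge\frac{\kappa^h}3.$$

For $v\in W_I$, some child has $\|v_{I'}\|\ge\|v\|/\sqrt B$. Apply the first assertion to $v_{I'}$, and use $\kappa\sqrt B\le B$. ∎

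### 7.2 Construction of the space

We build a tree of discs from the top down. A *disc of height $h$* is a set

$$D(z,I)=z+\{v\in E_I:\|v\|\le\rho_h\},$$

where $I$ is a block of height $h$. Start with $\rho_k=\gamma_{k+1}=1$, and with the unit ball of $E_k$ as the only disc of height $k$.

For $h=k,\dots,1$, set $\rho_{h-1}=\eta\gamma_{h+1}$, and treat each disc $D=D(z,I)$ of height $h$ as follows. Let $U_D$ be the set of points of $z+W_I$ within Euclidean distance $B\rho_{h-1}$ of $D$. For each child $I'$ of $I$, choose a finite subset of $U_D$ that is $\rho_{h-1}/(n\Lambda)$-dense in $U_D$. For each $z'$ in this subset, declare $D(z',I')$ a child of $D$.

The children of $D$ can be made pairwise disjoint. Indeed, $D(z',I')$ and $D(z'',I'')$ can meet only if $z'-z''\in E_{I'}+E_{I''}$, which is a proper subspace of $W_I$. So we may start with twice the required precision and perturb the centers generically within $U_D$.

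Having done this for all discs of height $h$, choose $0<\gamma_h\le\rho_{h-1}$ no larger than the Euclidean distance between any two children of the same such disc. The construction ensures that

$$\rho_{h-1}\le\eta\rho_h,\qquad\gamma_h\le\eta\gamma_{h+1}.\tag{20}$$

Discs of height zero are segments parallel to coordinate axes. Let $X_k$ be the set of their endpoints, with the metric $d(x,y)=\|x-y\|_\star$.

Put $\rho_{-1}=0$. Each child of a disc $D=D(z,I)$ of height $h$ lies within Euclidean distance $2B\rho_{h-1}$ of $D$. Summing a geometric series, we find that every $x\in X_k$ descending from $D$ satisfies

$$\operatorname{dist}_{\ell_2}(x,D)\le4B\rho_{h-1},\qquad x-z\text{ is supported on }I.\tag{21}$$

### 7.3 Proof of Theorem 3(a)

We first show that $d$ is comparable to a function of the Euclidean distance. Let $x,y$ be two endpoints whose lowest common ancestor $D(z,I)$ has height $h$. We claim that

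$$\frac{\kappa^h}{6B}\|x-y\|\le d(x,y)\le\kappa^h\|x-y\|.\tag{22}$$

The upper bound follows from (18) and (21). For $h=0$, the lower bound follows from Lemma 4.

For $h\ge1$, apply (21) to the two different children from which $x$ and $y$ descend. This gives $x-y=v+v'$, where

$$v\in W_I,\qquad\|v\|\ge\gamma_h,\qquad\|v'\|\le8B\rho_{h-2}\le8B\eta\gamma_h,$$

and $v'$ is supported on $I$. Hence $\|x-y\|\ge\gamma_h/2$ and $\|v'\|\le\|x-y\|/(12B)$. By Lemma 4 and (18),

$$d(x,y)\ge\kappa^h\Big(\frac{\|v\|}{3B}-\|v'\|\Big)\ge\frac{\kappa^h}{6B}\|x-y\|.$$

This proves (22).

Define $\nu(t)=\#\{1\le l\le k:\gamma_l/2\le t\}$ and $\omega(t)=t\kappa^{\nu(t)}$. We have just seen that $\nu(\|x-y\|)\ge h$. Also $\|x-y\|\le3\rho_h$ by (21), and $3\rho_h=3\eta\gamma_{h+2}<\gamma_{h+2}/2$ if $h+2\le k$. So $\nu(\|x-y\|)\le h+1$, and (22) becomes

$$d(x,y)\asymp_m\omega(\|x-y\|).\tag{23}$$

Next we show that $\omega$ is nearly linear, uniformly in $k$. Let $0<s\le t$ and $a=\nu(t)-\nu(s)$. If $a\ge1$, then (20), $\eta\le\kappa^{-k}$ and $a\le k$ give

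$$t/s\ge\eta^{-(a-1)}\ge\kappa^{(a-1)^2}.$$

Thus $a\le1+\sqrt{\log_\kappa(t/s)}$ in all cases. For every $\theta>0$, it follows that

$$\frac ts\le\frac{\omega(t)}{\omega(s)}\lesssim_{m,\theta}\Big(\frac ts\Big)^{1+\theta}.\tag{24}$$

Given $p\in[1,2)$, choose $\theta$ with $p(1+\theta)<2$. Then

$$\omega(t)^p\asymp_{m,p}\sum_{j\in\mathbb Z}\omega(2^j)^p\big(1-e^{-t^2/4^j}\big).\tag{25}$$

To bound the sum from above, use (24) and $1-e^{-u}\le\min\{1,u\}$. The terms then decay geometrically on both sides of $2^j=t$. To bound it from below, keep the term with $t\le2^j<2t$.

The Gaussian kernel is positive definite, so each function $1-\exp(-\|x-y\|^2/4^j)$ is a squared Hilbert distance. By (23) and (25), there are maps $\Phi_k$ from $X_k$ into Hilbert space with

$$\|\Phi_k(x)-\Phi_k(y)\|^2\asymp_{m,p}d(x,y)^p,\tag{26}$$

uniformly in $k$.

Form $X$ by gluing all the spaces $X_k$ at one base point $o$, with $d(x,y)=d(x,o)+d(o,y)$ for points in different pieces. Translate so that $\Phi_k(o)=0$, and place the images in orthogonal subspaces. Then (26) holds on all of $X$.

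Finally, Hilbert space has Markov type 2 with constant 1, because $1-\xi^t\le t(1-\xi)$ for every eigenvalue $\xi\in[-1,1]$ of a symmetric stochastic matrix. By (26), $X$ has Markov type $p$. ∎

### 7.4 Proof of Theorem 3(b)

Let $F:\mathbb R^{B^k}\to E_k$ be Lipschitz. For a block $I$ of height $h$ and any $z\in\mathbb R^{B^k}$, let $T_IF(z):E_I\to E_k$ be the average over $D(z,I)$ of the derivative of $F$ along that disc. By the divergence theorem,

$$T_IF(z)=\frac{m^h}{\rho_h}\operatorname*{avg}_{v\in E_I,\ \|v\|=1}F(z+\rho_hv)\,v^\top.\tag{27}$$

In particular, changing $F$ by at most $\delta$ on the boundary of the disc changes $T_IF(z)$ by at most $n\delta/\rho_h$ in Hilbert–Schmidt norm.

**Lemma 5.** *Suppose that $F$ is $\Lambda$-Lipschitz for the Euclidean norm and 1-Lipschitz on $(X_k,d)$. Then $\|T_IF(0)\|_{\rm HS}\le3B^{k/2}$ for the block $I$ of height $k$.*

*Proof.* Let $C_h$ be the maximum of $\|T_IF(z)\|_{\rm HS}$ over the discs $D(z,I)$ of height $h$ in the construction. At height zero this is a difference quotient between two points of $X_k$, so $C_0\le1$ by (18).

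Fix a disc $D=D(z,I)$ of height $h\ge1$. For each child $I'$ of $I$, formula (27) shows that $x\mapsto T_{I'}F(x)$ is $(n\Lambda/\rho_{h-1})$-Lipschitz. By the density of the centers,

$$\|T_{I'}F(x)\|_{\rm HS}\le C_{h-1}+1\qquad(x\in U_D).\tag{28}$$

Let $\xi_{I'}$ be independent random vectors, each uniform in the ball of radius $\rho_{h-1}$ in $E_{I'}$. Put $\bar F(x)=\mathbb E\,F(x+\sum_{I'}\xi_{I'})$. The derivative of $\bar F$ along $E_{I'}$ is

$$\mathbb E\,T_{I'}F\Big(x+\sum_{I''\ne I'}\xi_{I''}\Big).$$

This is continuous in $x$, so $\bar F$ is continuously differentiable on $z+W_I$.

For $x\in D$, the arguments in this expectation lie in $U_D$. By (28) and orthogonality, the derivative of $\bar F$ along $W_I$ has Hilbert–Schmidt norm at most $\sqrt B(C_{h-1}+1)$ at $x$. Restricting to $E_I$ and averaging over $D$ gives the same bound for $T_I\bar F(z)$.

Since $\|F-\bar F\|\le\Lambda B\rho_{h-1}$ everywhere, the operators $T_IF(z)$ and $T_I\bar F(z)$ differ by at most $n\Lambda B\eta\le1$. Therefore $C_h\le\sqrt B(C_{h-1}+1)+1$. As $\sqrt B\ge4$, this implies $C_h+2\le\sqrt B(C_{h-1}+2)$, and the lemma follows by induction. ∎

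We now choose the data. Put $\delta=4B\eta$. Every point of the top disc is within Euclidean distance $\eta$ of the center of one of its children. By (21), the descendants of that child lie within $2\eta$ of this center. So every point of the top disc is within $\delta$ of $X_k$.

Take a maximal $12\delta$-separated subset $\mathcal N$ of the unit sphere of $E_k$. For each $z\in\mathcal N$, choose $s(z)\in X_k$ with $\|s(z)-z\|\le\delta$. For distinct $z,z'$, Lemma 4 and (18) give

$$d(s(z),s(z'))\ge\Lambda\big(\tfrac13\|z-z'\|-2\delta\big)\ge\tfrac16\Lambda\|z-z'\|.$$

Thus $f(s(z))=\Lambda z/6$ defines a 1-Lipschitz map into $E_k\cong\ell_2^n$.

Suppose that $F:X_k\to E_k$ is a $K$-Lipschitz extension, where $K\ge1$. By (18), it is $K\Lambda$-Lipschitz for the Euclidean norm. Kirszbraun's theorem [Kir34] states that maps between subsets of Hilbert spaces extend with the same Lipschitz constant. So we may regard $F$ as a $K\Lambda$-Lipschitz map on $\mathbb R^{B^k}$.

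For a unit vector $v\in E_k$, comparison with a nearest point of $\mathcal N$ gives

$$\|F(v)-\Lambda v/6\|\le13K\Lambda\delta+2\Lambda\delta\le K/n.$$

Let $I$ be the top block. By (27), $T_IF(0)$ is within $K$ of $(\Lambda/6)\,\mathrm{Id}$ in Hilbert–Schmidt norm. Applying Lemma 5 to $F/K$ yields

$$\frac{\Lambda\sqrt n}6\le3KB^{k/2}+K\le4KB^{k/2}.$$

Since $\Lambda=(B/3)^{k/2}$ and $3^{k/2}\le n^\varepsilon$, we conclude that

$$e(X_k,\ell_2^n)\ge\frac{\sqrt n}{24\cdot3^{k/2}}\ge\frac{n^{1/2-\varepsilon}}{24}.$$

The space $X$ contains every $X_k$, and orthogonal projection shows that $e(X,\ell_2^n)$ is nondecreasing in $n$. Passing to the largest power of $m$ not exceeding a given $n\ge m$ gives

$$e(X,\ell_2^n)\ge\frac{n^{1/2-\varepsilon}}{24\sqrt m}.$$

For $n<m$ this bound is trivial. ∎

## 8 Conclusions and discussion

A dual averaging projection, averaged over stepsizes, gives Hölder extensions of optimal order in both the dimension of the target and the number of data points. The logarithmic saving has the same source in the upper and lower bounds: it counts the scales available to the construction. Theorem 3 shows that these rates cannot be derived from the Markov type of the domain alone.

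Our results leave two points unresolved. The constants in Theorem 2(a) and Proposition 1 differ by a factor of up to order $(2\alpha-1)^{-2}$, so we do not obtain a rate that is sharp uniformly as $\alpha\to1/2$. Also, the space in Theorem 3 is nonlinear, and the theorem does not decide (2) for Banach space domains.

## Appendix A: The dual averaging projection

### A.1 Proof of Lemma 1

The optimality condition for (4) says that

$$z_i-\|y_i\|^2+2\langle y_i,y(\mu)\rangle+\tau\log\mu_i$$

does not depend on $i$. Subtract the corresponding expression for $z'$ and $\mu'$, multiply by $\mu_i-\mu_i'$, and sum over $i$. This gives

$$2\|y(\mu)-y(\mu')\|^2+\tau\sum_i(\mu_i-\mu_i')\log\frac{\mu_i}{\mu_i'}=-\langle z-z',\mu-\mu'\rangle.$$

Put $\chi^2=\sum_i(\mu_i-\mu_i')^2/(\mu_i+\mu_i')$, so that $\chi^2\le2$. The inequality $(a-b)\log(a/b)\ge2(a-b)^2/(a+b)$ shows that the sum on the left is at least $2\chi^2$. By Cauchy–Schwarz, the right side is at most $\chi\sigma$. Hence

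$$2\|y(\mu)-y(\mu')\|^2\le\chi\sigma-2\tau\chi^2\le\min\Big\{\sqrt2\,\sigma,\ \frac{\sigma^2}{8\tau}\Big\}.\qquad∎$$

### A.2 Proof of Lemma 2

Write $g=g(x)$ and $\psi(\nu)=\sum_i\nu_i\log\nu_i$. By (3), $\|y_i-y_k\|^2\le8(g_i+g_k)$. Thus $0\le V(\nu)\le8\langle g,\nu\rangle$ for every $\nu\in\Delta$.

The Gibbs variational formula states that $\min_{\nu\in\Delta}\{\langle g,\nu\rangle/t+\psi(\nu)\}=-Z_x(t)$. The optimality of $\mu$ therefore gives

$$\frac{\langle g,\mu\rangle}\tau+\psi(\mu)\le\frac{9\langle g,\mu\rangle-V(\mu)}\tau+\psi(\mu)\le-Z_x(\tau/9).$$

The same formula gives $\langle g,\mu\rangle/(2\tau)+\psi(\mu)\ge-Z_x(2\tau)$. Subtracting proves the lemma. ∎
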